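# Inverse Source Problems and Observability for Evolution Equations with Rough Coefficients in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study parabolic and time-fractional equations in two space dimensions whose time-independent principal coefficients are not Lipschitz continuous. For bounded measurable coefficients, we prove unique continuation for weakly coupled elliptic systems and deduce that observation on any open set determines a separated source. For coefficients that are Hölder continuous with any positive exponent, we prove the parabolic observability inequality from any open set in any time. This yields null controllability of the heat equation and logarithmic stability for the source. All these conclusions are false for Hölder coefficients in dimension three. The proofs estimate the winding of random real combinations of the components of a solution.

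**Keywords** Inverse source problem, unique continuation, rough coefficients, observability, null controllability

**AMS Subject Classifications** 35R30, 35B60, 93B07, 35R11

## 1 Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded domain of class $C^2$, and put
$$\mathcal Lf:=-\operatorname{div}(a\nabla f)+b\cdot\nabla f+qf .$$
The coefficients $a,b,q$ and a density $\rho$ are real, bounded, measurable and independent of time. The matrix $a$ is symmetric and uniformly positive definite, and $\operatorname{ess\,inf}\rho>0$. Let $\mathcal R$ be the Dirichlet or the conormal Neumann boundary operator. With the Caputo derivative of order $\alpha\in(0,2)$, we consider
$$\begin{cases}(\rho\,\partial_t^\alpha+\mathcal L)u=\mu(t)h(x)&\text{in }\mathbb R_+\times\Omega,\\ u=\partial_t^{\lceil\alpha\rceil-1}u=0&\text{in }\{0\}\times\Omega,\\ \mathcal Ru=0&\text{on }\mathbb R_+\times\partial\Omega,\end{cases}\tag{1.1}$$
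where $h\in L^2(\Omega)$ and $\mu\in L^1(\mathbb R_+)$ has bounded support. Throughout, $\omega\subset\Omega$ is an arbitrary nonempty open set.

**Problem 1.1.** *How rough may $a$ be if $u|_{(0,T)\times\omega}$ is to determine the source, uniquely and stably? For $\alpha=1$, how rough may $a$ be if the homogeneous equation is to be observable from $\omega$?*

The question matters because such equations model diffusion in strongly heterogeneous media. For $a\in C^1$, uniqueness was proved by Kian, Liu and Yamamoto [KLY], following [JLLY, KSXY]. Their theorem assumes $h=0$ in $\omega$, and $\rho\equiv1$ or $b\equiv0$ according to the order. Later work treats wider classes of sources [JK, J]. This theory rests on unique continuation, which fails below Lipschitz regularity in dimensions $d\ge3$ [P, Mi]. Indeed, Filonov [F] constructed an operator with Hölder coefficients and a compactly supported eigenfunction, which gives an invisible source.

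Observability is known for smooth or Lipschitz coefficients [LR, FI], and for coefficients with jumps across smooth interfaces [DOP, LeR]. In one dimension it holds for $BV$ coefficients [FZ] and even for measurable ones [AE]. The plane is thus the remaining dimension in the problem of observability with nonsmooth coefficients; see [Z] for this problem.

In the plane, *real scalar* elliptic equations with measurable coefficients have the unique continuation property [BN, S, A]. Quantitative results for real solutions are in [KSW, LMNN]. These results do not settle Problem 1.1. If $b\not\equiv0$, the eigenfunctions may be complex, and observability concerns a solution together with many of its time derivatives. In both cases one meets a *system*, to which the scalar factorization through quasiconformal maps does not apply.

Our approach is to apply the scalar structure to a random real combination of the components. The coupling creates zeros of the wrong orientation, but only where this combination is unusually small. We show that their expected contribution is too small to destroy unique continuation. Counting zeros through Gaussian averages is a classical idea (see [EK]), and we use it here in a regularized form.

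Section 2 states the results, and Sections 3–5 prove them. Three auxiliary lemmas are collected in Section 6.

## 2 Preliminaries and Main Results

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, $|\cdot|$ for Euclidean norms, $B_r$ for the disc of radius $r$ about $0$, and $c,C$ for positive constants. Scalar operators act on vectors componentwise. The symbol $\mathbb E$ denotes expectation with respect to a standard Gaussian vector $g$ with *real* entries.

Identify $\mathbb R^2$ with $\mathbb C\ni\zeta$. To a complex one-form $\gamma=\gamma_1d\zeta_1+\gamma_2d\zeta_2=\gamma'd\zeta+\gamma''d\bar\zeta$ we attach the vector fields
$$X_\gamma:=\operatorname{Re}(\gamma_1,\gamma_2),\qquad J_\gamma:=\operatorname{Im}(\gamma_2,-\gamma_1).$$
Identifying two-forms with functions, we have
$$X_\gamma\cdot J_\gamma=|\gamma'|^2-|\gamma''|^2=\tfrac i2\gamma\wedge\bar\gamma,\qquad |X_\gamma-J_\gamma|=2|\gamma''|,\qquad d\operatorname{Im}\gamma=\operatorname{div}J_\gamma.\tag{2.1}$$

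Let $A=\rho^{-1}\mathcal L$ be defined in $L^2(\Omega;\rho\,dx)$ by its form, with the boundary condition $\mathcal R$. It has compact resolvent, and $\mathcal D(A)\subset C(\overline\Omega)$ continuously. Its numerical range lies inside a parabola around the positive axis. Hence for each $\theta_0\in(\pi/2,\pi)$ there is $z_0\ge1$ such that
$$\|(A+z)^{-1}\|\le C|z|^{-1}\quad\text{if }|\arg(z-z_0)|\le\theta_0.\tag{2.2}$$
In particular, $e^{-tA}$ is holomorphic for $\operatorname{Re}t>0$. As in [KLY], solutions are defined through the Laplace transform.

**Definition 2.1.** The solution of (1.1) is the function $u$ with $\widehat u(p)=\widehat\mu(p)(A+p^\alpha)^{-1}(h/\rho)$ for all large $p$.

Take $\theta_0>\alpha\pi/2$ in (2.2). Contour integration then shows that $u$ exists, and is the convolution of $\mu$ with a function of norm at most $Ct^{\alpha-1}e^{Ct}\|h\|$.

We distinguish two cases according to the regularity of $a$.

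**Case 1.** $a$ is bounded and measurable.

**Theorem 2.1.** *Let $U\in H^1_{\rm loc}(\Omega;\mathbb R^N)$ satisfy $\operatorname{div}(a\nabla U)\in L^2_{\rm loc}$ and*
$$|\operatorname{div}(a\nabla U)|\le K(|U|+|\nabla U|)\quad\text{a.e. in }\Omega$$
*for a constant $K$. If $U=0$ in $\omega$, then $U\equiv0$.*

**Corollary 2.1.** *Let $\alpha\in(0,2)$ and $T>0$.*

1. *If $\mu\not\equiv0$ in $(0,T)$ and $u=0$ in $(0,T)\times\omega$, then $h\equiv0$.*
2. *Let $u_j$ correspond to the sources $\mu_jh_j$ $(j=1,2)$. Suppose that $h_1\not\equiv0$ and that $\mu_1=\mu_2\not\equiv0$ in $(0,T_0)$ for some $T_0\le T$. If $u_1=u_2$ in $(0,T)\times\omega$, then $h_1=h_2$, and $\mu_1=\mu_2$ in $(0,T)$.*

For $N=1$, Theorem 2.1 is contained in [A]. To our knowledge it is new for $N\ge2$, even for a single equation with a complex potential. For planar domains and observation starting at $t=0$, Corollary 2.1 removes the restrictions of [KLY] on $a$, $\rho$, $b$ and $h|_\omega$. When $b\equiv0$, the scalar theory would suffice for this corollary.

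**Case 2.** $a\in C^\beta(\overline\Omega)$ for some $\beta\in(0,1)$. Put $\kappa:=1-\beta/12$.

**Theorem 2.2.** *There is $C>0$, independent of $N\in\mathbb N$, $\lambda\ge1$ and $\delta>0$, with the following property. Every real $U\in\mathcal D(A)^N$ such that $|\mathcal LU|\le\lambda(|U|+\delta)$ a.e. satisfies*
$$\sup_\Omega|U|\le e^{C\lambda^\kappa}\Big(\sup_\omega|U|+\delta\Big).$$

We have not optimized $\kappa$. What matters is that $\kappa<1$, which gives our principal result.

**Theorem 2.3.** *Let $m:=\kappa/(1-\kappa)$. There is $C>0$ such that, for all $T\in(0,1]$ and $v_0\in L^2(\Omega)$,*
$$\|e^{-TA}v_0\|\le e^{CT^{-m}}\int_0^T\!\!\int_\omega|e^{-tA}v_0|\,dx\,dt.\tag{2.3}$$
*In particular, if $b\equiv0$, the equation $\rho\,\partial_ty+\mathcal Ly=1_\omega F$, $\mathcal Ry=0$, is null controllable in $L^2(\Omega)$ in every positive time, with bounded controls $F$.*

**Corollary 2.2.** *Let $\alpha\in(0,2)$, $T>0$ and $\mu\not\equiv0$ in $(0,T)$. There are $C,\theta>0$ such that, for all $h\ne0$,*
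$$\|h\|_{H^{-1}(\Omega)}\le C\|h\|\left[\log\left(2+\frac{\|h\|}{\|u\|_{L^1(0,T;L^2(\omega))}}\right)\right]^{-\theta}.$$

We know of no earlier observability result for general Hölder coefficients in more than one dimension. Together with [AE] and [F], Theorem 2.3 shows that null controllability from arbitrary open sets holds for all time-independent Hölder coefficients exactly when $d\le2$. We do not prove (2.3) for merely measurable $a$, and we do not treat $\alpha=2$.

## 3 Proof of Theorem 2.1 and Corollary 2.1

*Proof of Theorem 2.1.* The inequality can be written as
$$\operatorname{div}(a\nabla U)=Q_0U+Q_1\partial_1U+Q_2\partial_2U$$
with bounded real matrices $Q_j$. By dilation and connectedness, it suffices to find $\varepsilon>0$ with the following property:

> If $U\in H^1(B_5)$ solves this system with $|Q_j|\le\varepsilon$, and $U=0$ in $B_1$, then $U=0$ in $B_2$.

Here $\varepsilon$ and the constants below depend only on $N$ and the ellipticity bounds. We normalize $U$ in Step 1, and argue by contradiction in Step 4.

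**Step 1.** We construct a stream function, using a matrix version of the multiplier device of [S, A]. For small $\varepsilon$, the $L^\infty$ estimate for the Dirichlet problem [GT, Theorem 8.16] and a Neumann series give a matrix $P\in I+H_0^1(B_5)$ with
$$\operatorname{div}(a\nabla P)+\sum_{j=1}^2\partial_j(PQ_j)=PQ_0,\qquad\|P-I\|_{L^\infty}+\|\nabla P\|_{L^2}\le C\varepsilon.$$
The field with components
$$\sum_ka_{jk}\big(P\partial_kU-(\partial_kP)U\big)-PQ_jU\qquad(j=1,2)$$
is divergence free and vanishes in $B_1$. It therefore equals $(\partial_2V_0,-\partial_1V_0)$ for some $V_0$ vanishing in $B_1$.

Put $V:=P^{-1}V_0$ and $F:=U+iV$. By Meyers' theorem [Mey], the gradients of $U$ and $P$ are locally in $L^r$ for some $r>2$. Thus $F\in H^1(B_4)\cap C(\overline{B_4})$, and we may assume $|F|\le1$ there. Moreover,
$$(\partial_2V,-\partial_1V)=a\nabla U+E,\qquad|E|\le\phi|F|,\qquad\|\phi\|_{L^2(B_4)}\le C\varepsilon.$$

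For large $n$, append a constant component and set
$$W:=(F,e^{-n}),\qquad M:=|W|,\qquad w:=g\cdot W.$$
Since $g$ is real, $w$ satisfies the same first-order relation as each component of $F$. Ellipticity gives $k<1$ such that
$$|\bar\partial w|\le k|\partial w|+C|y|,\tag{3.1}$$
where $y:=g\cdot(E,0)$ is linear in $g$ and $\mathbb E|y|^2\le\phi^2M^2$.

**Step 2.** We show that a regularization of $\log|w|$ is almost a subsolution. Put
$$\eta:=\frac\varepsilon n,\quad S:=|w|^2+\eta^2M^2,\quad\Phi:=\tfrac12\log S,\quad\gamma:=\frac{\bar w\,dw}S,\quad\mathcal E:=\frac{|y|^2+\eta^2|\nabla M|^2}S.$$
Apply Lemma 6.2 with $Z=(w,\eta M)$ and $\vartheta=0$. By (3.1),
$$\operatorname{div}J_\gamma=\frac{2\eta^2}{S^2}\left(|M\partial w-w\,\partial M|^2-|M\bar\partial w-w\,\bar\partial M|^2\right)\ge-C\mathcal E.$$
We also have $|\gamma''|\le k|\gamma'|+C\sqrt{\mathcal E}$ and $|X_\gamma-\nabla\Phi|\le\sqrt{\mathcal E}$.

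Changing $\gamma''$ by at most $C\sqrt{\mathcal E}$ produces a form $\tilde\gamma$ with $|\tilde\gamma''|\le k|\tilde\gamma'|$. By (2.1), $J_{\tilde\gamma}=\tilde aX_{\tilde\gamma}$ for a measurable, possibly nonsymmetric matrix $\tilde a$, whose ellipticity bounds depend only on $k$. Hence $|J_\gamma-\tilde a\nabla\Phi|\le C\sqrt{\mathcal E}$. It follows that
$$\int\tilde a\nabla\Phi\cdot\nabla\xi\le C\int\left(\mathcal E\xi+\sqrt{\mathcal E}\,|\nabla\xi|\right)\tag{3.2}$$
for all bounded nonnegative $\xi\in H_0^1(B_4)$.

**Step 3.** We estimate the error. Lemma 6.1, applied with $z=w/M$ and $s=\eta$, gives
$$\mathbb E\,\mathcal E\le C\left(\eta^{-1}\phi^2+\eta|\nabla\log M|^2\right).\tag{3.3}$$
Since $M\le2$, the same bound holds for $\mathbb E[S\mathcal E]$.

Choose $\chi\in C_0^\infty(B_4)$ equal to $1$ on $B_3$, and put $D:=\int\chi^2|\nabla\log M|^2<\infty$. For large $n$ we have $-2n\le\Phi\le S$. Taking $\xi=\chi^2(\Phi+2n)$ in (3.2) yields
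$$\int\chi^2|\nabla\Phi|^2\le C\int|\nabla\chi|^2(\Phi+2n)^2+C\int\chi^2(n+S)\mathcal E.$$
Now $\mathbb ES=(1+\eta^2)M^2$, so $\nabla\log M=\mathbb E[S\nabla\Phi]/\mathbb ES$. As $\mathbb ES^2\le3(\mathbb ES)^2$, this implies $|\nabla\log M|^2\le3\,\mathbb E|\nabla\Phi|^2$. Taking expectations above, we obtain
$$D\le Cn^2+Cn(\varepsilon^2/\eta+\eta D)\le Cn^2+C\varepsilon D.$$
For small $\varepsilon$ this gives $D\le Cn^2$. By (3.3) and Markov's inequality, we can fix $g$ such that
$$|g|\le C,\qquad\int_{B_3}\mathcal E\le C\varepsilon n.\tag{3.4}$$
For this $g$ there is a constant $C_1$ with $\Phi\le C_1$ in $B_3$ and $\Phi\le C_1-n$ in $B_1$.

**Step 4.** Suppose that $U(x_0)\neq0$ for some $x_0\in B_2$. The component $O$ of $\{U\ne0\}$ containing $x_0$ is not contained in $B_3$. Otherwise we could test the system with $U1_O$, and Poincaré's inequality would give $U=0$ in $O$ for small $\varepsilon$. So there is an arc $\Gamma\subset O\cap\overline{B_{5/2}}$ of diameter at least $1/2$. It does not depend on $n$.

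Let $\psi$ solve $\operatorname{div}(\tilde a\nabla\psi)=0$ in $B_3\setminus\overline{B_1}$, with $\psi=1$ on $\partial B_1$ and $\psi=0$ on $\partial B_3$. The boundary Hölder estimate and Harnack's inequality give $\psi\ge2c_1$ on $\overline{B_{5/2}}\setminus B_1$, where $c_1>0$ depends only on $k$. Define
$$\xi:=\min\{(\Phi-C_1+n\psi)_+,\ c_1n\}\in H_0^1(B_3\setminus\overline{B_1}).$$
Since $\int\tilde a\nabla\Phi\cdot\nabla\xi=\int\tilde a\nabla\xi\cdot\nabla\xi$, (3.2) and (3.4) imply
$$\int|\nabla\xi|^2\le C\varepsilon n^2.$$
On $\Gamma$ we have $\Phi\ge\log(\eta\min_\Gamma|U|)=-o(n)$. Hence the continuous function $\xi$ equals $c_1n$ on $\Gamma$ for large $n$. Integration along parallel lines meeting $\Gamma$ gives $\int|\nabla\xi|^2\ge cn^2$. This is a contradiction if $\varepsilon$ is small enough. ∎

*Proof of Corollary 2.1.* (1) By Lemma 6.3 and analytic continuation, the meromorphic function $G(z):=(A+z)^{-1}(h/\rho)$ vanishes in $\omega$. At a pole, its leading Laurent coefficient would be an eigenfunction of $A$ vanishing in $\omega$. Theorem 2.1, applied to the pair formed by its real and imaginary parts, excludes this. Thus $G$ is entire.

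The resolvent maps $L^2$ boundedly into $L^\infty$, so it is a Hilbert–Schmidt operator. By Carleman's inequality [DS, §XI.6], $G$ is a quotient of entire functions of order at most $2$, and therefore has order at most $2$. Apply (2.2) with $\theta_0$ close to $\pi$. The Phragmén–Lindelöf and Liouville theorems give $G\equiv0$, and hence $h\equiv0$.

(2) Part (1) on the interval $(0,T_0)$ gives $h_1=h_2$. Then $u_1-u_2$ has the source $(\mu_1-\mu_2)h_1$. Since $h_1\not\equiv0$, part (1) forces $\mu_1=\mu_2$ in $(0,T)$. ∎

## 4 Proof of Theorem 2.2

Put $Y:=(|U|^2+\delta^2)^{1/2}$. Let $\Lambda\ge\sqrt\lambda$ be a large parameter, and set
$$\varepsilon:=\Lambda^{-\beta/2},\quad n:=\varepsilon^{1/3}\Lambda^2=\Lambda^{2\kappa},\quad p:=\frac1{\varepsilon n},\quad\eta:=\varepsilon^{-1/3}p,\quad\ell:=\log\Lambda.\tag{4.1}$$
Then
$$\Lambda\le\varepsilon n,\qquad\Lambda^{-2}\le p\le\eta\le\Lambda^{-1},\qquad\Lambda\eta^{-1/2}=\varepsilon^{1/2}n.$$
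All constants, including the lower threshold for $\Lambda$, are independent of $U,N,\lambda,\delta$. In Steps 1–4 we work near a fixed point of $\overline\Omega$.

**Step 1.** We derive a first-order inequality.

At a boundary point, we use isothermal coordinates and then a conformal map to flatten the boundary and make $a$ scalar. Both maps are $C^{1,\beta}$ diffeomorphisms, by the Korn–Lichtenstein and Kellogg–Warschawski theorems [AIM, Po]. Reflect $a$ evenly, and reflect $U$ oddly or evenly according to $\mathcal R$. The reflected operator has a $C^\beta$ principal coefficient and bounded lower-order coefficients. It therefore suffices to consider an interior point.

We next pass to nondivergence form through harmonic coordinates, as in [OZ]. Solve $\operatorname{div}(a\nabla x_j^*)=0$ in a small disc with boundary values $x_j$. By the Schauder estimates, $x^*=(x_1^*,x_2^*)$ is a local $C^{1,\beta}$ coordinate system. In these coordinates the principal matrix $a^*\in C^\beta$ has divergence-free columns. Hence
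$$\operatorname{div}(a^*\nabla f)=\operatorname{tr}(a^*\nabla^2f)\qquad\text{for }f\in H^2_{\rm loc}.$$
Solving the Dirichlet problem for the operator on the right [GT, Corollary 9.18] and using the maximum principle, we find that $U\in W^{2,r}_{\rm loc}$ in the variable $x^*$, for all $r<\infty$.

Let $\zeta$ be a $C^{1,\beta}$ isothermal coordinate for $a^*$, centered at our point and scaled so that the chart contains $\overline{B_8}$. From now on, derivatives and integrals refer to $\zeta$ unless indicated otherwise. Put $e_0:=\partial x^*\in C^\beta(\overline{B_8};\mathbb C^2)$. Then $a^*$ is a positive multiple of $\operatorname{Re}(e_0\otimes\bar e_0)$. Mollification gives a smooth $e$ with
$$|e-e_0|\le C\Lambda^{-\beta},\qquad|\nabla e|\le C\Lambda.$$
Define
$$W:=e\cdot\nabla_{x^*}U\in H^1\cap C^0,\qquad w:=g\cdot W,\qquad H:=\nabla_{x^*}^2(g\cdot U).$$
Because $g\cdot U$ is real, $|w|$ is comparable with $|\nabla(g\cdot U)|$, and
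$$|H|\le C\left(|e_0\cdot He_0|+|e_0\cdot H\bar e_0|\right).$$
Up to errors $O(\Lambda^{-\beta}|H|+\Lambda|w|)$, we have $\partial w=e_0\cdot He_0$ and $\bar\partial w=e_0\cdot H\bar e_0$. The last expression is a bounded multiple of $\operatorname{tr}(a^*H)$. So, with $E:=C(\mathcal LU-qU)$ and $\Lambda$ large,
$$|\bar\partial w|\le\varepsilon|\partial w|+C\Lambda|w|+|g\cdot E|,\qquad|E|\le C\Lambda^2Y,\qquad|\nabla Y|\le C|W|.\tag{4.2}$$

**Step 2.** We introduce a function $M$ comparable with $|W|+\Lambda Y$. For $(W,Y)\in\mathbb C^N\times\mathbb R_+$, define $M>0$ by
$$\mathbb E\log S=0,\quad\text{where}\quad S:=|z|^2+s^2,\quad z:=\frac wM,\quad s^2:=\tau^4+\eta^2,\quad\tau:=\frac{\Lambda Y}M.\tag{4.3}$$
As a function of $M$, the expectation has negative derivative and decreases from $+\infty$ to $\log\eta^2<0$. Hence $M$ is well defined and smooth in $(W,Y)$.

Jensen's inequality gives $\mathbb ES\ge1$. The bounds $S\ge\tau^4$ and $\mathbb E\log|w|^2\ge\log|W|^2-C$ give $\tau\le1$ and $|W|\le CM$. Consequently
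$$1\le\mathbb ES\le C,\qquad c(|W|+\Lambda Y)\le M\le C(|W|+\Lambda Y),$$
and Lemma 6.1 applies.

Define the one-form
$$\gamma:=\frac1\varpi\,\mathbb E\,\frac{\bar z\,dw/M+2\tau^4\,d\log Y}S,\qquad\varpi:=\mathbb E\,\frac{|z|^2+2\tau^4}S.\tag{4.4}$$
By Lemma 6.1, $1-C\eta\le\varpi\le2$. Differentiating (4.3) shows that $\operatorname{Re}\gamma=d\log M$.

We apply Lemma 6.2 on $\mathbb C^N\times\mathbb R_+$, with $Z=(z,\tau^2,\eta)$, $(k_1,k_2,k_3)=(1,2,0)$ and $\vartheta=\operatorname{Im}\gamma$. Then
$$DZ=\big(dw/M-z\gamma,\ \ 2\tau^2(d\log Y-\gamma),\ \ 0\big),$$
$$\Theta_{12}=\tau^2\Big(\frac{dw}M+z\gamma-2z\,d\log Y\Big),\quad\Theta_{13}=\eta\Big(\frac{dw}M-z\gamma\Big),\quad\Theta_{23}=2\eta\tau^2(d\log Y-\gamma).$$
By (4.4), $\mathbb E\big[S^{-1}\sum\bar Z_jDZ_j\big]=0$. Take expectations in Lemma 6.2 and pull back to $B_8$. With $\mathcal K:=\operatorname{div}J_\gamma$, this gives
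$$\varpi\mathcal K=2(\mathcal P-\mathcal N),\qquad\mathcal P:=\mathbb E\sum_{j<l}\frac{|\Theta_{jl}'|^2}{S^2},\qquad\mathcal N:=\mathbb E\sum_{j<l}\frac{|\Theta_{jl}''|^2}{S^2}.\tag{4.5}$$
By (2.1), we have in the sense of distributions
$$\Delta\log M=\mathcal K+\operatorname{div}R,\qquad|R|=2|\gamma''|.\tag{4.6}$$

**Step 3.** We bound $\mathcal K$ from below. Put
$$G:=\frac{|\partial W|}M,\qquad\sigma:=\frac{\tau^2}{\tau^2+\eta},\qquad\Pi:=s^2\,\mathbb ES^{-1}.$$
Then $\tau^2/s\le2\sigma$ and, by Lemma 6.1, $\Pi\le Cs\le C(\eta+\sigma)$. From (4.2) we get $|E|/M\le C\Lambda\tau$ and $|\nabla\log Y|\le C\Lambda/\tau$. Hence (4.4) and Lemma 6.1 yield
$$|\gamma'|\le C\ell(G+\Lambda),\qquad|\gamma''|\le C\ell(\varepsilon G+\Lambda).\tag{4.7}$$

The formulas for $\Theta_{jl}$ imply
$$\sum|\Theta_{jl}''|^2\le Cs^2|\bar\partial w/M|^2+CS\left(s^2|\gamma''|^2+\Lambda^2\tau^2\right),$$
$$s^2|\partial w/M|^2\le C\sum|\Theta_{jl}'|^2+CS\left(s^2|\gamma'|^2+\Lambda^2\tau^2\right).$$
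Insert (4.2) into the first inequality and then use the second. Divide by $S^2$ and take expectations. By Lemma 6.1, the term containing $g\cdot E$ contributes at most $C\Lambda^2\tau^2/s$. We obtain
$$\mathcal N\le C\varepsilon^2\mathcal P+C\ell^2\Pi(\varepsilon^2G^2+\Lambda^2)+C\Lambda^2\sigma.\tag{4.8}$$

We claim that
$$\Pi G^2\le C\left(\eta G^2+\ell^2\mathcal P+\Lambda^2\sigma\right).\tag{4.9}$$
If $\tau^2\le\eta$, this follows from $\Pi\le C\eta$. Suppose that $\tau^2>\eta$, so that $s^2\le2\tau^4$ and $\sigma\ge1/2$. The random variable
$$y:=\partial w/M+z\gamma'-2z\,\partial\log Y$$
is linear in $g$, and $\Theta_{12}'=\tau^2y$. The last estimate of Lemma 6.1 gives $\Pi\,\mathbb E|y|^2\le C\mathcal P$. Expressing $\partial w/M$ through $y$ in (4.4), we find
$$\Big(\varpi+\mathbb E\frac{|z|^2}S\Big)\gamma'=\mathbb E\frac{\bar zy}S+O(\Lambda/\tau).$$
Therefore $|\gamma'|^2\le C\ell^2\,\mathbb E|y|^2+C\Lambda^2/\tau^2$. By the definition of $y$, the same bound holds for $G^2=\mathbb E|\partial w/M|^2$. Since $\Pi\le C\tau^2$, (4.9) follows.

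As $\varepsilon^2\ell^4\to0$, the multiples of $\mathcal P$ arising from (4.8) and (4.9) are absorbed in (4.5). Thus
$$\mathcal K\ge-C\ell^2\left[\eta(\varepsilon^2G^2+\Lambda^2)+\Lambda^2\sigma\right].\tag{4.10}$$

**Step 4.** We prove a Carleman estimate with the small exponent $p$. Fix $0\le\chi\in C_0^\infty(B_8)$, and a function $\varphi$ that is smooth and satisfies $\Delta\varphi\ge1$ and $|\nabla\varphi|\ge1$ near $\operatorname{supp}\chi$. We claim that, for large $\Lambda$,
$$\int\chi^2(Me^{n\varphi})^p\le\int|\nabla\chi|^2(Me^{n\varphi})^p.\tag{4.11}$$
Put $v:=\log M+n\varphi$ and $\xi:=\chi e^{pv/2}$, and let
$$I_0:=\int\xi^2,\quad I_1:=\int\xi^2|\nabla v|^2,\quad I_2:=\int|\nabla\chi|^2e^{pv},\quad I:=nI_0+pI_1+pI_2.$$
Test (4.6) with $\xi^2$. By (4.7), (4.10), Young's inequality and $p\le\eta$,
$$I\le C\ell^2\eta\int\xi^2(\varepsilon^2G^2+\Lambda^2)+C\ell^2\Lambda^2\int\xi^2\sigma+Cp^{-1}I_2.\tag{4.12}$$

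We estimate the first term on the right. Taking the $L^2$ norm in $g$ in (4.2) gives $|\bar\partial W|\le\varepsilon|\partial W|+C\Lambda M$. Since $\xi W/M\in H_0^1(B_8)$, its $\partial$ and $\bar\partial$ derivatives have equal $L^2$ norms. Using $|\nabla\log M|\le|\nabla v|+Cn$, we deduce
$$\int\xi^2G^2\le C(n^2I_0+I_1+I_2).$$
By (4.1), the first term on the right of (4.12) is therefore at most $C\ell^2\varepsilon^{2/3}I$.

For the second term, put $f:=\frac12\log(1+\tau^2/\eta)$. Then $0\le f\le C\ell$ and
$$\nabla f=\sigma(\nabla\log Y-\nabla v+n\nabla\varphi),\qquad\sigma|\nabla\log Y|\le C\Lambda\eta^{-1/2}=C\varepsilon^{1/2}n.$$
Multiply the identity by $\xi^2\nabla\varphi$ and integrate by parts. The term $-\int f\xi^2\Delta\varphi$ is nonpositive, so
$$n\int\xi^2\sigma\le C\varepsilon^{1/2}nI_0+C\ell\,I_0^{1/2}(I_1+I_2)^{1/2}\le C\ell\,\varepsilon^{1/2}I,$$
where we used $np=1/\varepsilon$. Since $\Lambda^2/n=\varepsilon^{-1/3}$, the second term is at most $C\ell^3\varepsilon^{1/6}I$.

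Both terms can be absorbed for large $\Lambda$. Hence $I_0\le C\varepsilon I_2$, which proves (4.11).

**Step 5.** We pass to supremum norms. Let $\zeta_0\in B_1$ and $0<r<1/4$, and write $\varrho:=|\zeta-\zeta_0|$. On the annulus $\mathcal A:=\{r\le\varrho\le6\}$ take $\varphi:=216/\varrho$. Choose $\chi$ supported in the interior of $\mathcal A$ and equal to $1$ near $\mathcal A_0:=\{3r\le\varrho\le3\}$.

The scalar interior gradient estimate, applied to every unit combination of the components of $U$, gives
$$|\nabla U(\zeta)|+M(\zeta)\le Cn\sup_{\zeta+B_{1/n}}Y\qquad(\zeta\in\mathcal A).\tag{4.13}$$
Suppose that $Ye^{n\varphi}$ attains its maximum over $\mathcal A$ at a point $\zeta_*\in\mathcal A_0$. Then $Y\le CY(\zeta_*)$ within distance $2/n$ of $\zeta_*$. By (4.13), $M\ge Y\ge Y(\zeta_*)/2$ within distance $c/n$. Restrict the left side of (4.11) to this disc, and use (4.13) on the right side. We get
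$$\sup_{\mathcal A}Ye^{n\varphi}\le(Cn)^{C/p}\sup_{\mathcal A\setminus\mathcal A_0}Ye^{n\varphi}.$$
This also holds trivially if the maximum is attained outside $\mathcal A_0$.

Now $(Cn)^{C/p}=e^{o(n)}$. Moreover $\varphi\ge108$ on $B_1\cap\mathcal A$, while $\varphi\le72$ for $\varrho\ge3$. Therefore
$$\sup_{B_1}Y\le e^{Cn}\sup_{\zeta_0+B_{3r}}Y+e^{-n}\sup_{B_8}Y.$$
Since $\Lambda\ge\sqrt\lambda$ was any sufficiently large number, this holds for all $n\ge C\lambda^\kappa$. Optimizing in $n$ gives $\theta\in(0,1)$ such that
$$\sup_{B_1}Y\le e^{C\lambda^\kappa}\Big(\sup_{\zeta_0+B_{3r}}Y\Big)^\theta\Big(\sup_\Omega Y\Big)^{1-\theta}.$$

Cover $\overline\Omega$ by finitely many of the neighborhoods corresponding to $B_1$. As $\Omega$ is connected, we can iterate the last estimate along chains starting in $\omega$. With new $C$ and $\theta>0$,
$$\sup_\Omega Y\le e^{C\lambda^\kappa}\Big(\sup_\omega Y\Big)^\theta\Big(\sup_\Omega Y\Big)^{1-\theta}.$$
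Dividing by the last factor completes the proof. ∎

## 5 Proof of Theorem 2.3 and Corollary 2.2

*Proof of Theorem 2.3.* We may assume that $v_0$ is real. Put $v(t):=e^{-tA}v_0$, and fix a disc $\omega'\Subset\omega$, a time $t\in(0,1/2]$ and $N\in\mathbb N$.

For complex $t'$ with $|t'-t|\le t/2$, we have $\|v(t')\|_{L^\infty}\le Ct^{-1}\|v_0\|$. Cauchy's estimates give
$$\|\partial_t^kv(t)\|_{L^\infty}\le Ct^{-1}k!\,(2/t)^k\|v_0\|.\tag{5.1}$$
Set
$$\lambda:=12N/t,\qquad U_k:=\lambda^{-k}\partial_t^kv(t),\qquad U:=(U_0,\dots,U_{N-1}),\qquad\delta:=Ct^{-1}2^{-N}\|v_0\|.$$
Then $\mathcal LU_k=-\lambda\rho U_{k+1}$ and $|U_N|\le\delta$. Hence $|\mathcal LU|\le C\lambda(|U|+\delta)$, and Theorem 2.2 applies with $\omega'$ in place of $\omega$.

We estimate $U$ in $\omega'$. By (5.1), the Taylor polynomial of $v$ at $t$ of degree $N-1$ differs from $v$ by at most $\delta$ on $[3t/4,5t/4]$. If a polynomial $Q$ of degree at most $N$ is bounded by $1$ on $[-1,1]$, then Bernstein's lemma gives $|Q(z)|\le e^{N|z|}$, and so $|Q^{(k)}(0)|\le(eN)^k$. Since $4e<12$, it follows that, for $k<N$,
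$$\sup_{\omega'}|U_k|\le\sup_{[3t/4,5t/4]\times\omega'}|v|+\delta\le Ct^{-2}\|v\|_{L^1((0,2t)\times\omega)}+\delta.$$
The last step is Moser's local boundedness estimate.

Write $s=2t$, use $\|v(s)\|\le C\|v(t)\|$, and absorb powers of $N/s$ into the exponential. We obtain
$$\|v(s)\|\le e^{C_2(N/s)^\kappa}\left(\|v\|_{L^1((0,s)\times\omega)}+2^{-N}\|v(0)\|\right)\qquad(0<s\le1,\ N\in\mathbb N).$$

We finish with the telescoping argument of L. Miller [Ml]. Because $\kappa<1$, there is $K\ge1$ such that $L:=C_2(2K)^\kappa$ satisfies $2^mL\le K\log2$. Choose $N=\lceil Ks^{-m}\rceil$. Since $(m+1)\kappa=m$,
$$e^{-Ls^{-m}}\|v(s)\|\le\|v\|_{L^1((0,s)\times\omega)}+e^{-L(s/2)^{-m}}\|v(0)\|.$$
Apply this on the intervals $(s_j,s_{j-1})$, where $s_j:=2^{-j}T$:
$$e^{-Ls_j^{-m}}\|v(s_{j-1})\|-e^{-Ls_{j+1}^{-m}}\|v(s_j)\|\le\|v\|_{L^1((s_j,s_{j-1})\times\omega)}.$$
Summation over $j\ge1$ proves (2.3).

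If $b\equiv0$, then $A$ is self-adjoint, and null controllability with bounded controls follows from (2.3) by the usual Hahn–Banach duality. ∎

*Proof of Corollary 2.2.* Normalize $\|h\|=1$, put $f:=h/\rho$, and write $\|u\|_{L^1(0,T;L^2(\omega))}=e^{-2TP}$. It suffices to consider large $P$.

Represent
$$e^{-tA}f=\frac1{2\pi i}\int e^{tz}(A+z)^{-1}f\,dz$$
over the boundary of $\{|z-z_0|\ge1,\ |\arg(z-z_0)|\le3\pi/4\}$. Use Lemma 6.3 where $|z-z_0|\le P^\alpha$, and (2.2) elsewhere. This gives
$$\|e^{-tA}f\|_{L^2(\omega)}\le C\exp(-cP^{\theta_2})\quad(1\le t\le2),\qquad\theta_2:=\min\{\theta_1,\alpha\}.$$
By Theorem 2.3, $\|e^{-2A}f\|$ satisfies the same bound.

For large $z_1$, the function $e^{-t(A+z_1)}f$ is bounded in the sector $|\arg t|\le\pi/4$, and its norm is at most $C\exp(-cP^{\theta_2})$ for $t\ge2$. By the two-constants theorem, its norm is at most $C\exp(-ct^2P^{\theta_2})$ for $0<t\le2$. Multiply by $e^{-t}$ and integrate. We find that $\phi:=(A+z_1+1)^{-1}f$ satisfies $\|\phi\|\le CP^{-\theta_2/2}$.

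Finally, the equation for $\phi$ and coercivity give
$$\|h\|_{H^{-1}(\Omega)}^2\le C\|\phi\|_{H^1(\Omega)}^2\le C\|h\|\,\|\phi\|\le CP^{-\theta_2/2}.\qquad∎$$

## 6 Appendix

**Lemma 6.1.** *Let $z\in\mathbb C$ and $y\in\mathbb C^k$ depend linearly on $g$, with $\mathbb E|y|^2=1$. Let $0<s\le2$ and $S:=|z|^2+s^2$, and assume $1\le\mathbb ES\le C_0$. Then, with $C$ depending only on $C_0$,*
$$\mathbb E\frac{1+|y|^2}S\le\frac Cs,\qquad\mathbb E\frac{|y|}{\sqrt S}\le C\log\frac4s,\qquad\mathbb E\frac1S\le C\,\mathbb E\frac{|y|^2}{S^2}.$$

*Proof.* The first two estimates are clear if $s^2\ge1/2$. Otherwise $\operatorname{Re}z$ or $\operatorname{Im}z$ has variance at least $1/4$. After a rotation of $g$, we then have $|z|\ge|g_1|/2$. Since $\mathbb E[\,|y|^2\mid g_1]\le1+g_1^2$, both estimates follow by integration in $g_1$.

For the third, rotate $g$ so that $|z|^2=\sum\nu_jg_j^2$, and put $m_j:=\mathbb E[g_j^2S^{-2}]$. Jensen's inequality for the weight $g_j^2$ gives $m_j\ge(\mathbb E[g_j^2S])^{-2}\ge(3C_0)^{-2}$. Gaussian integration by parts then gives
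$$\mathbb ES^{-1}=\mathbb E[g_j^2S^{-1}]+2\nu_jm_j\le\sqrt{m_j}+2C_0m_j\le Cm_j.$$
As $S$ is even in each $g_j$, the number $\mathbb E[|y|^2S^{-2}]$ is a convex combination of the $m_j$. ∎

**Lemma 6.2.** *On an open subset of a Euclidean space, let $Z_j$ be finitely many smooth complex functions with $S:=\sum|Z_j|^2>0$. Let $\vartheta$ be a smooth real one-form, and let $k_j\in\mathbb R$. Put*
$$DZ_j:=dZ_j-ik_jZ_j\vartheta,\qquad\Theta_{jl}:=Z_l\,DZ_j-Z_j\,DZ_l.$$
*Then*
$$d\operatorname{Im}\frac{\sum\bar Z_jDZ_j}S=\frac i{S^2}\sum_{j<l}\Theta_{jl}\wedge\overline{\Theta_{jl}}-\frac{\sum k_j|Z_j|^2}S\,d\vartheta.$$
*Moreover, on smooth one-forms, $d$ commutes in the sense of distributions with pull-back by continuous $H^1$ maps.*

*Proof.* By perturbation, it suffices to work where all $Z_j\ne0$. Put
$$p_j:=|Z_j|^2/S,\qquad\xi_j:=d\log|Z_j|,\qquad\psi_j:=d\arg Z_j-k_j\vartheta.$$
The left side is $d\sum p_j\psi_j$, and $dp_j=2p_j\sum_lp_l(\xi_j-\xi_l)$. So the left side equals
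$$2\sum_{j<l}p_jp_l(\xi_j-\xi_l)\wedge(\psi_j-\psi_l)-\sum k_jp_j\,d\vartheta.$$
This is the right side, because $\Theta_{jl}=Z_jZ_l\big(\xi_j-\xi_l+i(\psi_j-\psi_l)\big)$.

For the last assertion, mollify the map. The pulled-back one-forms converge in $L^2_{\rm loc}$, and the pulled-back two-forms converge in $L^1_{\rm loc}$. ∎

The last lemma is a quantitative form of the argument by Titchmarsh's theorem and time-analyticity in [KLY]. It needs no regularity of $a$.

**Lemma 6.3.** *Let $\mu\not\equiv0$ in $(0,T)$. There are positive constants $z_0,\theta_1,P_0,c,C$ with the following property. If $\|h\|=1$, $P\ge P_0$ and $\|u\|_{L^1(0,T;L^2(\omega))}\le e^{-2TP}$, then*
$$\|(A+z)^{-1}(h/\rho)\|_{L^2(\omega)}\le C\exp(-cP^{\theta_1})$$
*whenever $1\le|z-z_0|\le P^\alpha$ and $|\arg(z-z_0)|\le3\pi/4$.*

*Proof.* Choose $\theta_0\in(3\pi/4,\pi)$ in (2.2) so that $\nu:=\pi/(2\theta_0)$ satisfies $\alpha\nu<1$. Let $G(z)$ be the restriction of $(A+z)^{-1}(h/\rho)$ to $\omega$. Splitting the Laplace integral at $T$ gives
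$$|\widehat\mu(p)|\,\|G(p^\alpha)\|_{L^2(\omega)}\le Ce^{-Tp}\qquad(P\le p\le2P).$$
By the Ahlfors–Heins theorem [B, §7.2] and the Paley–Wiener theorem,
$$p^{-1}\log|\widehat\mu(p)|\to-\inf\operatorname{supp}\mu>-T$$
as $p\to\infty$ outside a set of finite logarithmic length. Hence $\|G(p^\alpha)\|_{L^2(\omega)}\le Ce^{-cP}$ on at least half of $[P,2P]$.

In the variable $\zeta=(z-z_0)^\nu$, the function $G$ is bounded and holomorphic in the right half-plane. Put $R:=P^{\alpha\nu}$. The bound $Ce^{-cP}$ holds on a subset of $[cR,CR]$ of measure at least $cR$. By the two-constants theorem it holds, with a smaller $c$, on the disc $|\zeta-R|\le R/2$. Outside this disc, the maximum principle gives
$$\log\|G\|_{L^2(\omega)}\le C-cP\log\left|\frac{\zeta+R}{\zeta-R}\right|.$$
In the stated range of $z$, the last logarithm is at least $c/R$. The lemma follows with $\theta_1=1-\alpha\nu$. ∎
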